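\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{thm}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}

\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\E}{\mathbf{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title{Nearly Optimal Evolution Time for Sparse Hamiltonian Learning via Adaptively Iterative Thresholding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines, up to logarithmic factors in $k$, the total evolution time needed to learn a quantum Hamiltonian with $k$ unknown Pauli terms. We first prove a randomized isometry property for quantum dynamics. Then we show that an adaptively iterative thresholding algorithm built on this property converges linearly and learns every coefficient to accuracy $\epsilon$ in evolution time $O(\sqrt{k}\log^7(2k)/\epsilon)$. The best previous bound was $\widetilde O(k/\epsilon)$. The algorithm is computationally efficient, uses forward evolution only, and assumes no locality. It needs time $\widetilde O(k^{1/2+1/p}/\epsilon)$ for the $\ell_p$ norm of the coefficients and $\widetilde O(k^{3/2}/\epsilon)$ for the operator norm. Finally, we prove lower bounds showing that none of these exponents can be improved, even with time reversal. The operator norm bound is tight as soon as there are at least $k$ qubits, which answers a question of Abbas et al.
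\end{abstract}

\section{Introduction}

Let $\mathcal P=\{I,X,Y,Z\}^{\otimes n}$ be the set of $n$-qubit Pauli strings, and let $\mathcal P^*$ be the set of those other than the identity. For $x\in\mathbf R^{\mathcal P^*}$, put $H(x)=\sum_P x_PP$. In sparse Hamiltonian learning one must estimate an unknown vector $x^*$ with
\begin{equation}
\|x^*\|_0\le k,\qquad \|x^*\|_\infty\le 1,
\label{promise}
\end{equation}
by applying the evolutions $e^{-\ii tH(x^*)}$, $t>0$, interleaved with known gates and measurements. The support of $x^*$ is not given, and a term may act on any number of qubits. The main cost is the \emph{total evolution time} $T$, the sum of all the times $t$ that are used. Already for one coefficient, accuracy $\epsilon$ requires $T=\Omega(1/\epsilon)$. This is the Heisenberg limit.

One family of methods reaches this limit by assuming locality. It includes algorithms for known local interactions \cite{HTFS,DOS} and for unknown local interactions \cite{BLMT,MFPT}. Recently, Shin and Tong \cite{ShinTong} obtained $T=\widetilde O(k/\epsilon)$ for $\ell_2$ error when each term acts on a bounded number of qubits.

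A second family assumes only (\ref{promise}). For $\ell_\infty$ error, Zhao \cite{Zhao} obtained $T=\widetilde O(k/\epsilon)$ using time reversal, and Hu et al. \cite{Hu} obtained $\widetilde O(k^2/\epsilon)$ without it. Later, Sinha and Tong \cite{SinhaTong} and Abbas et al. \cite{Abbas} reached $\widetilde O(k/\epsilon)$ with forward evolution. For the operator norm this gives $\widetilde O(k^2/\epsilon)$, whereas the lower bounds in \cite{Abbas} are $\Omega(\sqrt k/\epsilon)$ in general and $\Omega(k/\epsilon)$ when there are enough qubits. Finding the optimal evolution time is the first open question listed in \cite{Abbas}.

We approach this question through the adaptively iterative thresholding (AIT) algorithm of compressed sensing. Wang, Zeng, Peng, Chang and Xu \cite{WZPCX} proved its linear convergence from two inequalities. First, a restricted isometry property between two different norms bounds the error before thresholding. Second, if the threshold is the $(k+1)$-th largest magnitude, then it is no larger than that error, so thresholding restores sparsity at a controlled loss. The second inequality does not require linear measurements. Our main task is therefore to find a substitute for the first one in quantum dynamics.

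\subsection{Main Contributions}

\begin{enumerate}
\item[i)] We show that a suitable random control keeps the dynamics of a sparse residual $r$ linear in each coordinate for a time of about $1/(\sqrt k\|r\|_\infty)$. Without control, linearity can fail at time $1/(k\|r\|_\infty)$. The control is computed recursively from smaller learning problems (Propositions \ref{prop_iso} and \ref{prop_control}).

\item[ii)] We prove that the resulting AIT algorithm converges linearly and reaches $\ell_\infty$ error $\epsilon$ with $T=O(\sqrt k\log^7(2k)/\epsilon)$, independently of $n$ (Theorems \ref{thm_conv} and \ref{thm_main}).

\item[iii)] We prove that $T=\Omega(k^{1/2+1/p}/\epsilon)$ is necessary for $\ell_p$ error, and that $T=\Omega(k^{3/2}/\epsilon)$ is necessary for operator norm error when $n\ge k$ (Theorems \ref{thm_lp} and \ref{thm_op}). The algorithm attains both bounds up to a factor $O(\log^7(2k))$.
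\end{enumerate}

Section II describes the algorithm, and Section III introduces the randomized isometry property. Sections IV and V give the upper and lower bounds. Section VI compares them with earlier results, Section VII discusses their scope, and Section VIII concludes. The proofs are collected in the Appendices.

{\bf Notations.}
Logarithms are to base 2, and $\widetilde O$ hides logarithmic factors. For $G\subset\mathcal P^*$, the vector $x_G$ agrees with $x$ on $G$ and vanishes elsewhere. The entrywise product of vectors is $x\circ y$. We write $I$ for the identity string and $\one$ for an identity operator. The Bell basis of $2n$ qubits is the orthonormal basis
$$
\ket P=(P\otimes\one)\,2^{-n/2}\sum_{\omega\in\{0,1\}^n}\ket\omega\ket\omega,\qquad P\in\mathcal P .
$$
For $x\in\mathbf R^{\mathcal P^*}$ and $P\in\mathcal P^*$, we put
$$
\ket x=\sum_Px_P\ket P,\qquad K(x)=\ket x\bra I+\ket I\bra x,\qquad
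O_P=\frac{\ii}{2}\big(\ket I\bra P-\ket P\bra I\big).
$$

\section{Adaptively Iterative Thresholding Algorithm}

We call a vector \emph{accessible} if it has the form $x^*_G-w$, where $w$ is known and $G$ consists of the strings in $\mathcal P^*$ that commute with a known list of Pauli strings. The vector $x^*$ is accessible. Accessibility is preserved when we subtract a known vector or restrict to another set of the same kind.

For an accessible $r$ and a known $v$, an \emph{ideal experiment} of cost $t$ prepares and measures the state
\begin{equation}
\psi(r,v,t)=\exp\big(-\ii t\,[H(r)\otimes\one-K(v)]\big)\ket I .
\label{state}
\end{equation}
Appendix D shows that this state can be prepared to any accuracy with forward evolution time exactly $t$. We measure it either in the Bell basis or by the following method.

\begin{lemma}[Classical shadows \cite{HKP}]
\label{lem_shadow}
Apply a uniformly random Clifford unitary $U$ to a state $\psi$ of $2n$ qubits, and measure in the computational basis with outcome $b$. For every traceless Hermitian $O$, the number $(4^n+1)\bra bUOU^\dagger\ket b$ has mean $\bra\psi O\ket\psi$ and variance at most $3\,\mathrm{tr}(O^2)$.
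\end{lemma}

We call this number a shadow estimate of $O$. The algorithm may use any efficiently computable thresholding function $\eta_\tau$ with the following properties.

{\bf Assumption 1.} For all $\tau\ge0$ and $u\in\mathbf R$:
\begin{enumerate}
\item \textbf{Cutoff.} $\eta_\tau(u)=0$ if $|u|\le\tau$.
\item \textbf{Bounded shrinkage.} $|\eta_\tau(u)|\le|u|$ and $|\eta_\tau(u)-u|\le\tau$.
\end{enumerate}
This covers the whole class in \cite{WZPCX}, including hard, soft, half and SCAD thresholding. To a sparsity level $k$ we attach the parameters
\begin{equation}
\begin{gathered}
J=\lceil\log(256k)\rceil,\qquad j_0=\min\{J-1,\ \lceil21+5\log J\rceil\},\\
W=J2^{j_0},\qquad N=2^{37}W^2k,\qquad k_j=\lfloor256Jk2^{-j}\rfloor .
\end{gathered}
\label{param}
\end{equation}
Algorithm 1 learns an accessible $k$-sparse vector $h$ with $\|h\|_\infty\le\Delta$, where $0<\epsilon<\Delta\le1$. It estimates its residuals by Algorithm 2, which in turn calls Algorithm 1 at smaller sparsity levels. Every call uses fresh randomness.

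\begin{center}
\begin{tabular}{p{0.92\linewidth}}
\toprule
\textbf{Algorithm 1: $\mathrm{AIT}(h;k,\Delta,\epsilon)$}\\
\midrule
\textbf{\emph{Initialization}}: Put $x^{(0)}=0$ and $L=\lceil\log(\Delta/\epsilon)\rceil$. Perform Steps 1--3 for $m=0,\dots,L-1$.\\
\textbf{\emph{Step 1}}: Let $\delta=2^{-m}\Delta$, and let $M_m$ be the least odd integer that is at least $\log(2^{11}Nk(L-m)^2)$. Run $\mathrm{Est}(h-x^{(m)};k,\delta)$ a total of $M_m$ times. Let $g^{(m)}$ be the entrywise median of the outputs, clipped to $[-\delta,\delta]$.\\
\textbf{\emph{Step 2}}: Put $u=x^{(m)}+g^{(m)}$. Let $\tau$ be the $(k+1)$-th largest magnitude in $u$, with $\tau=0$ if $\|u\|_0\le k$.\\
\textbf{\emph{Step 3}}: Put $x^{(m+1)}_P=\eta_\tau(u_P)$ for all $P$.\\
\textbf{\emph{Output}}: $x^{(L)}$.\\
\bottomrule
\end{tabular}
\end{center}

\begin{center}
\begin{tabular}{p{0.92\linewidth}}
\toprule
\textbf{Algorithm 2: $\mathrm{Est}(r;k,\delta)$}\\
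\midrule
\textbf{\emph{Step 1}}: Draw $Q_1,\dots,Q_J$ independently and uniformly from $\mathcal P$. Let $\chi_j(P)=1$ if $P$ commutes with $Q_j$, and $\chi_j(P)=-1$ otherwise. Put $G_0=\mathcal P^*$ and $G_j=\{P\in G_{j-1}:\chi_j(P)=1\}$.\\
\textbf{\emph{Step 2}}: Put $\delta_j=2^{(j_0-j)/2}\delta$. For $0\le j\le j_0$, let $y_j=0$. For $j_0<j<J$, let $y_j$ be the output of $\mathrm{AIT}(r_{G_j};k_j,\delta,\delta_j)$ with all entries of magnitude at most $\delta_j$ set to zero.\\
\textbf{\emph{Step 3}}: Form the control vector $v=-\sum_{j=0}^{J-1}2^j\chi_{j+1}\circ y_j$, and put $t=1/(2^{11}W\sqrt{2k}\,\delta)$.\\
\textbf{\emph{Step 4}}: Measure $N$ copies of $\psi(r,v,t)$ in the Bell basis, and let $\mathcal C$ be the set of outcomes other than $I$. Measure $N$ further copies as in Lemma \ref{lem_shadow}. For $P\in\mathcal C$, let $o_P$ be the mean of the $N$ shadow estimates of $O_P$. For $P\notin\mathcal C$, let $o_P=0$.\\
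\textbf{\emph{Output}}: $g=v+o/t$.\\
\bottomrule
\end{tabular}
\end{center}

\begin{remark}
If $j_0=J-1$, then Algorithm 2 makes no recursive call. Otherwise $2^{j_0}\ge2^{21}J^5$. Since also $2^{J-1}<256k$, in that case
\begin{equation}
k_j\ge J\quad(j_0<j<J),\qquad \sum_{j_0<j<J}k_j\le 256Jk2^{-j_0}\le 2^{-13}J^{-4}k .
\label{children}
\end{equation}
Hence the recursion terminates.
\end{remark}

\begin{remark}
The estimate $g^{(m)}$ may have many more than $k$ nonzero entries. The adaptive threshold makes every iterate $k$-sparse, whatever the measurement outcomes. If $h$ is $k$-sparse, every residual is therefore $2k$-sparse, and its $\ell_2$ norm is at most $\sqrt{2k}$ times its $\ell_\infty$ norm.
\end{remark}

\section{Randomized Isometry Property}

Fix $r$ and $t$, and write $z=r-v$. Step 4 of Algorithm 2 measures the nonlinear map
$$
\mu_P(z)=t^{-1}\bra\psi O_P\ket\psi,\qquad \psi=\psi(r,r-z,t).
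$$
This map plays the part that $A^TA$ plays for a sensing matrix $A$ in \cite{WZPCX}, and we want it to be close to the identity in each coordinate. For the times $t$ that we need, this is false on some sparse vectors (see Section VII). It is true on random vectors of the following kind.

\begin{definition}
A random vector $z\in\mathbf R^{\mathcal P^*}$ is $(S,\sigma)$-\emph{balanced} if it is supported in the fixed set $S$, $\E z_P^2\le\sigma^2$ for all $P$, and $\E z_Pz_Q=0$ for all $P\ne Q$.
\end{definition}

\begin{prop}
\label{prop_iso}
Let $r$ and $t>0$ be fixed, and let $z$ be $(S,\sigma)$-balanced. Then for every $P\in\mathcal P^*$,
$$
\E|\mu_P(z)-z_P|\le t\sigma\Big(\tfrac12\|r\|_2+\sigma\sqrt{2|S|}\Big).
$$
\end{prop}

The proof is in Appendix A. The bound involves $\|r\|_2$ and does not involve $\|H(r)\|_\op$, which can be as large as $\|r\|_1$.

\subsection{Construction of a Balanced Residual}

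To use Proposition \ref{prop_iso}, we must make $r-v$ balanced without knowing $r$. Since $r_{G_j}-2r_{G_{j+1}}=-\chi_{j+1}\circ r_{G_j}$, telescoping gives
\begin{equation}
r=-\sum_{j=0}^{J-1}2^j\chi_{j+1}\circ r_{G_j}+2^Jr_{G_J}.
\label{telescope}
\end{equation}
The control vector is obtained by dropping the last term and replacing each $r_{G_j}$ by its estimate $y_j$. The error of $y_j$ may be biased, but it is multiplied by the fresh signs $\chi_{j+1}$.

We say that AIT is \emph{reliable at level $k$} if, for all $0<\epsilon<\Delta\le1$ and all accessible $h$ with $\|h\|_0\le k$ and $\|h\|_\infty\le\Delta$, its output satisfies $\|x^{(L)}-h\|_\infty\le\epsilon$ with probability at least $1-1/(128k)$.

\begin{prop}
\label{prop_control}
Suppose that AIT is reliable at all levels below $k$. Let $r$ be accessible with support $S$, where $|S|\le2k$ and $\|r\|_\infty\le\delta\le1$. Then Algorithm 2 has the following properties.
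\begin{enumerate}
\item[(i)] There is an $(S,2\sqrt W\delta)$-balanced vector $\tilde z$ such that $\Pr[r-v\ne\tilde z]\le3/128$.
\item[(ii)] For each $P\in\mathcal P^*$, $\Pr[|g_P-r_P|>\delta/4]\le1/16$.
\end{enumerate}
\end{prop}

The proof is in Appendix B.

\section{Convergence Analysis}

\subsection{Linear Convergence}

\begin{thm}
\label{thm_conv}
Let $h$ be accessible with $\|h\|_0\le k$ and $\|h\|_\infty\le\Delta$, and run Algorithm 1 with ideal experiments. With probability at least $1-1/(128k)$,
$$
\|x^{(m)}-h\|_\infty\le2^{-m}\Delta\qquad\text{for all } m=0,\dots,L .
$$
In particular, AIT is reliable at every level.
\end{thm}

The proof is in Appendix C.

\subsection{Evolution Time for the $\ell_\infty$ Norm}

The cost of an iteration is essentially proportional to the inverse of the current error. By linear convergence, the last iterations dominate the total. This leads to our main result.

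\begin{thm}
\label{thm_main}
Let $n,k\ge1$ and $0<\epsilon<1$. There is an algorithm using only forward evolution that, for every $x^*$ satisfying (\ref{promise}), outputs a $k$-sparse $\hat x$ such that $\|\hat x-x^*\|_\infty\le\epsilon$ with probability at least $0.98$. On every run its total evolution time is
$$
T=O\Big(\frac{\sqrt k\,\log^7(2k)}{\epsilon}\Big).
$$
It uses $\widetilde O(k\log(2/\epsilon))$ experiments, and $\mathrm{poly}(n,k,1/\epsilon)$ queries, gates and classical operations.
\end{thm}

The proof is in Appendix D.

\subsection{Evolution Time for Other Norms}

The error $\hat x-x^*$ is $2k$-sparse, so $\|\hat x-x^*\|_p\le(2k)^{1/p}\|\hat x-x^*\|_\infty$. Moreover, $\|H(x)\|_\op\le\|x\|_1$. Rescaling $\epsilon$ in Theorem \ref{thm_main} gives the following.

\begin{coro}
\label{coro}
With probability at least $0.98$, the same algorithm achieves
\begin{enumerate}
\item[(i)] $\|\hat x-x^*\|_p\le\epsilon$ with $T=O(k^{1/2+1/p}\log^7(2k)/\epsilon)$, for any given $p\in[1,\infty]$;
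\item[(ii)] $\|H(\hat x)-H(x^*)\|_\op\le\epsilon$ with $T=O(k^{3/2}\log^7(2k)/\epsilon)$.
\end{enumerate}
\end{coro}

\section{Tightness of the Analysis}

The lower bounds hold in a stronger access model. A \emph{learner} is a finite rooted tree acting on the $n$ qubits and an ancilla of any finite dimension, starting from a fixed pure state. At an internal node $\nu$ it applies $\exp(-\ii t_\nu H\otimes C_\nu)$. Here $H$ is the unknown Hamiltonian, $t_\nu\ge0$, and $C_\nu$ is a Hermitian operator on the ancilla with $\|C_\nu\|_\op\le1$. It then applies a measurement with Kraus operators $A_{\nu,c}$, where $\sum_cA_{\nu,c}^\dagger A_{\nu,c}=\one$, and moves to the child $c$ given by the outcome. Each leaf carries an output. The time $T$ is the largest value of $\sum t_\nu$ along a path.

This model allows adaptivity, quantum memory, time reversal ($C_\nu=-\one$) and controlled evolution ($C_\nu$ a projector). The output need not be sparse.

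\begin{thm}
\label{thm_lp}
There is an absolute constant $c>0$ such that the following holds for $63\le k<4^n$, $p\in[1,\infty]$ and $0<\epsilon\le1/2$. If a learner achieves $\|\hat x-x^*\|_p\le\epsilon$ with probability at least $2/3$ for every $x^*$ satisfying (\ref{promise}), then
$$
T\ge c\,k^{1/2+1/p}/\epsilon .
$$
\end{thm}

The proof is in Appendix E. Its instances share one support. Thus, in the worst case and for these norms, not knowing the support costs only logarithmic factors.

Since $\|H(x)\|_\op\ge\|x\|_2$, Theorem \ref{thm_lp} gives only $\Omega(k/\epsilon)$ for the operator norm. The next theorem gains a factor $\sqrt k$ from the difficulty of finding the support.

\begin{thm}
\label{thm_op}
Let $n\ge k\ge16$ and $0<\epsilon\le1/32$. Suppose that, for every $k$-sparse $x^*$ with $\|x^*\|_1\le1$, a learner outputs $\hat H$ such that $\|\hat H-H(x^*)\|_\op\le\epsilon$ with probability at least $2/3$. Then
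$$
T\ge\frac{\lfloor k/2\rfloor^{3/2}}{1024\,\epsilon}.
$$
\end{thm}

The proof is in Appendix F.

\begin{remark}
The question in \cite{Abbas} is phrased for a time-constrained distance. For a constant time budget, that distance is at most a constant times the operator norm distance, and the two are equivalent on traceless Hamiltonians of norm at most one \cite[Result 2]{Abbas}. Appendix F uses the error guarantee only through the distance between two such Hamiltonians. Hence Corollary \ref{coro}(ii) and Theorem \ref{thm_op} carry over with different constants.
\end{remark}

\section{Comparison with Previous Works}

\subsubsection{On the bounds}

Table \ref{tab} lists the closest results. In its first three rows, the last two entries follow from the $\ell_\infty$ bound as in Corollary \ref{coro}.

\begin{table}[h]
\centering
\caption{The product $\epsilon T$, up to logarithmic factors}
\label{tab}
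\begin{tabular}{llccc}
\toprule
Result & Setting & $\ell_\infty$ & $\ell_2$ & Operator norm\\
\midrule
\cite{Zhao} & time reversal & $k$ & $k^{3/2}$ & $k^2$\\
\cite{Hu} & forward evolution & $k^2$ & $k^{5/2}$ & $k^3$\\
\cite{SinhaTong,Abbas} & forward evolution & $k$ & $k^{3/2}$ & $k^2$\\
\cite{ShinTong} & bounded locality & & $k$ & \\
\midrule
Theorem \ref{thm_main}, Corollary \ref{coro} & forward evolution & $k^{1/2}$ & $k$ & $k^{3/2}$\\
Theorems \ref{thm_lp}, \ref{thm_op} & lower bounds & $k^{1/2}$ & $k$ & $k^{3/2}$ (for $n\ge k$)\\
\bottomrule
\end{tabular}
\end{table}

\begin{enumerate}
\item[(i)] {\bf Shorter evolution time.}
For general sparse Hamiltonians we gain a factor $\sqrt k$ in each norm. The number of experiments matches that of \cite{Abbas} up to logarithmic factors.

\item[(ii)] {\bf Fewer assumptions.}
Square-root dependence on the number of terms was known in two special settings. Castaneda and Wiebe \cite{CW} obtain it for a known list of terms, using controlled forward and backward evolution (see Table 1 of \cite{Zhao}). He et al. \cite{He} obtain nearly matching bounds of order $2^n/\epsilon$ for dense Hamiltonians at high precision. Neither gives $\sqrt k$ when the $k$ terms are hidden among $4^n$ candidates.

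\item[(iii)] {\bf Stronger lower bounds.}
Lower bounds that grow with the number of parameters appear in \cite{MFPT,Abbas,CLS,ShinTong,He}. In particular, the case $p=\infty$ of Theorem \ref{thm_lp} is, up to logarithmic factors, the dense bound of \cite{He} on about $\frac12\log k$ qubits. Theorem \ref{thm_op} raises the exponent for the operator norm from $1$ to $3/2$.
\end{enumerate}

\subsubsection{On the techniques}

The outer iteration and the bound on its threshold come from \cite{WZPCX}. Cancelling the current estimate and halving the error is standard in Hamiltonian learning \cite{DOS,BLMT,Zhao,Hu}. Reshaping a Hamiltonian by Pauli conjugation is used in \cite{HTFS}, and restriction to the terms that commute with random strings is the isolation technique of \cite{Abbas}. Reading coefficients from Choi-type states by Bell sampling and shadows follows \cite{CW,Zhao,Hu}. Identity (\ref{telescope}) is of the kind used in recursive sketching \cite{BO} and multilevel Monte Carlo \cite{Giles}. The lower bounds use dimension counting as in \cite{FGGS} and the Fourier description of a random oracle as in \cite{Zhandry}.

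To our knowledge, the new ingredients are the linearization by a balanced residual, its recursive construction, and the averaged rank potential of Appendix F.

\section{Discussion}

\subsection{With vs Without the Control Vector}

Let $r$ equal $\delta$ on the $k=2^n-1$ nonidentity strings of $\{I,Z\}^{\otimes n}$, and let $\Pi_0$ project onto the all-zero state. Then $H(r)=\delta((k+1)\Pi_0-\one)$, and
$$
e^{-\ii tH(r)}=e^{\ii\delta t}\big(\one+(e^{-\ii(k+1)\delta t}-1)\Pi_0\big).
$$
With $v=0$, every nonidentity Bell amplitude has modulus at most $2/(k+1)$ at all times. The linear value $t\delta$ is therefore wrong once $t\gg1/(k\delta)$. So the control vector cannot be omitted from Algorithm 2.

\subsection{Limitations}

The constants and the power of the logarithm are large, and we make no claim about practical performance. The algorithm uses ancillas and fast, noiseless control, whereas that of \cite{Abbas} needs no ancillas and tolerates preparation and measurement errors.

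For the $\ell_p$ norms our bounds match, up to logarithmic factors, for all $63\le k<4^n$. For the operator norm they match when $n\ge k$, and so they determine the best bound that is uniform in $n$. When $n$ is much smaller than $k$, they leave a gap between $\max\{k,n^{3/2}\}/\epsilon$ and $k^{3/2}/\epsilon$.

\section{Conclusion}

We have carried the two-inequality analysis of adaptively iterative thresholding over to quantum dynamics. The restricted isometry assumption is replaced by a randomized property that the algorithm itself enforces. As a result, up to logarithmic factors in $k$, the worst-case evolution time for learning a $k$-sparse Hamiltonian is $k^{1/2+1/p}/\epsilon$ in the $\ell_p$ norm and $k^{3/2}/\epsilon$ in the operator norm. Time reversal and controlled evolution do not improve these exponents.

\section*{Appendix A: Proof of Proposition \ref{prop_iso}}

\begin{proof}
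Let $\Pi=\one-\ket I\bra I$ and $V=\Pi(H(r)\otimes\one)\Pi$. The vector $(H(r)\otimes\one)\ket I=\ket r$ is orthogonal to $\ket I$. Hence $H(r)\otimes\one=V+K(r)$, and the generator in (\ref{state}) is $V+K(z)$. Note that $V$ does not depend on $z$. For fixed $P$, the products $QP$ are distinct Pauli strings up to phases, so
\begin{equation}
\|V\ket P\|\le\|(H(r)\otimes\one)\ket P\|=\|r\|_2 .
\label{column}
\end{equation}

Write the state at time $s\in[0,t]$ as $a(s)\ket I+\phi(s)$, with $\phi(s)$ orthogonal to $\ket I$. The Schr\"odinger equation reads
$$
a'=-\ii\langle z|\phi\rangle,\qquad \phi'=-\ii V\phi-\ii a\ket z,\qquad a(0)=1,\quad\phi(0)=0 .
$$
Therefore
$$
\phi(s)=-\ii\int_0^sa(s')e^{-\ii(s-s')V}\ket z\,ds' .
$$
Since $|a|\le1$, we get $\|\phi(s)\|\le s\|z\|_2$, and then $|a(s)-1|\le s^2\|z\|_2^2/2$. It follows that
$$
|\overline{a(t)}a(s)-1|\le\min\{2,\ t^2\|z\|_2^2\}\le\sqrt2\,t\|z\|_2 .
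$$
By the definition of $O_P$,
$$
\mu_P(z)=\frac1t\,\mathrm{Re}\big(\ii\,\overline{a(t)}\langle P|\phi(t)\rangle\big)
=\frac1t\,\mathrm{Re}\int_0^t\overline{a(t)}a(s)\bra Pe^{-\ii(t-s)V}\ket z\,ds .
$$
Consequently,
\begin{equation}
|\mu_P(z)-z_P|\le\frac1t\int_0^t\big|\bra P(e^{-\ii sV}-\one)\ket z\big|\,ds+\sqrt2\,t\|z\|_2|z_P| .
\label{split}
\end{equation}

The vector $f_s=(e^{\ii sV}-\one)\ket P$ is deterministic. By the spectral theorem and (\ref{column}), $\|f_s\|\le s\|r\|_2$. Because $z$ is balanced,
$$
\E|\langle f_s|z\rangle|^2=\sum_Q|\langle f_s|Q\rangle|^2\,\E z_Q^2\le\sigma^2s^2\|r\|_2^2 .
$$
So the first term of (\ref{split}) has expectation at most $t\sigma\|r\|_2/2$. By the Cauchy--Schwarz inequality, $\E(\|z\|_2|z_P|)\le\sigma^2\sqrt{|S|}$. Adding the two bounds proves the proposition.
\end{proof}

\section*{Appendix B: Proof of Proposition \ref{prop_control}}

\begin{proof}
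(i) A nonidentity string commutes with exactly half of $\mathcal P$. Applying this to $P$ and to $PQ$ gives, for distinct $P,Q\in\mathcal P^*$,
\begin{equation}
\E\chi_j(P)=0,\qquad\E\chi_j(P)\chi_j(Q)=0,\qquad\Pr[P\in G_j]=2^{-j}.
\label{characters}
\end{equation}
For $0\le j<J$, put $e_j=r_{G_j}-y_j$. Let $\mathcal A_j$ be the event that $e_j$ is supported in $S\cap G_j$ and $\|e_j\|_\infty\le2\delta_j$. For $j\le j_0$ this event always holds, because $y_j=0$ and $\delta_j\ge\delta$.

Let $j>j_0$. Since $\E|S\cap G_j|\le2k2^{-j}$, Markov's inequality gives $\Pr[|S\cap G_j|>k_j]\le1/(128J)$. If $|S\cap G_j|\le k_j$, then by (\ref{children}) and the hypothesis, the recursive call has error at most $\delta_j$ except with probability $1/(128k_j)\le1/(128J)$. When it has this accuracy, Step 2 sets every entry outside $S\cap G_j$ to zero, and it changes no entry by more than $\delta_j$. Thus $\mathcal A_j$ holds except with probability $2/(128J)$.

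Also, $\Pr[S\cap G_J\ne\emptyset]\le2k2^{-J}\le1/128$. Define $\tilde e_j=e_j$ on $\mathcal A_j$ and $\tilde e_j=0$ otherwise, and put
$$
\tilde z=-\sum_{j=0}^{J-1}2^j\chi_{j+1}\circ\tilde e_j .
$$
By (\ref{telescope}), $r-v=\tilde z$ whenever all the $\mathcal A_j$ hold and $S\cap G_J=\emptyset$. This fails with probability at most $3/128$.

The vector $\tilde z$ is always supported in $S$. The string $Q_{j+1}$ is independent of $(Q_1,\dots,Q_j,\tilde e_0,\dots,\tilde e_j)$, since the calls up to index $j$ do not use it. Expand $\E\tilde z_P\tilde z_Q$, and in each term average first over the string with the largest index. By (\ref{characters}), the terms with two different indices $j$ vanish, and all terms vanish if $P\ne Q$. What remains is
$$
\E\tilde z_P^2=\sum_{j=0}^{J-1}4^j\,\E(\tilde e_j)_P^2
\le\sum_{j=0}^{J-1}4^j\cdot4\delta_j^2\cdot\Pr[P\in G_j]
=4J2^{j_0}\delta^2=4W\delta^2 .
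$$

(ii) Put $\sigma=2\sqrt W\delta$. Then $\|r\|_2\le\sigma\sqrt{2k}$, and Proposition \ref{prop_iso} gives
$$
\E|\mu_P(\tilde z)-\tilde z_P|\le2t\sigma^2\sqrt{2k}=\delta/256 .
$$
By Markov's inequality and (i), the vector $z=r-v$ satisfies
\begin{equation}
\Pr[|\mu_P(z)-z_P|>\delta/8]\le4/128+3/128 .
\label{linerr}
\end{equation}

Now condition on $v$. Put $\psi=\psi(r,v,t)$ and $\gamma=t\delta/8$, so that $N\gamma^2=256$. We have $|\bra\psi O_P\ket\psi|\le|\langle P|\psi\rangle|$. Hence the inequality $|o_P-\bra\psi O_P\ket\psi|>\gamma$ requires one of the following events.
\begin{enumerate}
\item[(a)] $|\langle P|\psi\rangle|>\gamma$ and $P\notin\mathcal C$. This has probability at most $e^{-256}$.
\item[(b)] The mean of the shadow estimates of $O_P$ has error more than $\gamma$. Since $\mathrm{tr}(O_P^2)=1/2$, Lemma \ref{lem_shadow} and Chebyshev's inequality bound this probability by $3/512$.
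\end{enumerate}
So $\Pr[|o_P/t-\mu_P(z)|>\delta/8]\le1/128$. Finally,
$$
g_P-r_P=(o_P/t-\mu_P(z))+(\mu_P(z)-z_P),
$$
and (\ref{linerr}) gives a total failure probability of at most $8/128$.
\end{proof}

\section*{Appendix C: Proof of Theorem \ref{thm_conv}}

The bound on $\tau$ in the next lemma is the case $q=\infty$ of \cite[Lemma 3]{WZPCX}.

\begin{lemma}
\label{lem_thr}
If $\|h\|_0\le k$, then Steps 2 and 3 of Algorithm 1 satisfy $\tau\le\|u-h\|_\infty$ and $\|x^{(m+1)}-h\|_\infty\le2\|u-h\|_\infty$.
\end{lemma}

\begin{proof}
If $\tau>0$, then at least $k+1$ indices satisfy $|u_P|\ge\tau$. One of them has $h_P=0$, so $\tau\le|u_P-h_P|$. The second claim follows from $\|x^{(m+1)}-u\|_\infty\le\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_conv}]
We use strong induction on $k$, so Proposition \ref{prop_control} is available. For $k=1$ its hypothesis is empty.

Condition on the first $m$ iterations, and suppose that $r=h-x^{(m)}$ satisfies $\|r\|_\infty\le\delta=2^{-m}\Delta$. This is true for $m=0$. The vector $r$ is accessible and $2k$-sparse. For one call of Algorithm 2, put
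$$
\pi_P=\Pr[|g_P-r_P|>\delta/4].
$$
Proposition \ref{prop_control} gives $\pi_P\le1/16$. By (\ref{children}) we always have $\|v\|_0\le k$, so $\|g-r\|_0\le3k+N\le2N$. Taking expectations, $\sum_P\pi_P\le2N$.

The median at $P$ can have error more than $\delta/4$ only if at least $(M_m+1)/2$ of the calls do. Clipping does not increase the error, because $|r_P|\le\delta$. Therefore
\begin{align*}
\Pr[\|g^{(m)}-r\|_\infty>\delta/4]
&\le\sum_P2^{M_m}\pi_P^{(M_m+1)/2}
\le2^{M_m}4^{-(M_m-1)}\sum_P\pi_P\\
&\le8N2^{-M_m}\le\frac1{256k(L-m)^2}.
\end{align*}
Outside this event, $\|u-h\|_\infty=\|g^{(m)}-r\|_\infty\le\delta/4$. Lemma \ref{lem_thr} then gives $\|x^{(m+1)}-h\|_\infty\le\delta/2$. Since $\sum_{i\ge1}i^{-2}<2$, the failure probabilities add up to at most $1/(128k)$.
\end{proof}

\section*{Appendix D: Proof of Theorem \ref{thm_main}}

\begin{proof}
We run $\mathrm{AIT}(x^*;k,1,\epsilon)$. The number and the durations of the experiments depend only on the numerical parameters. Thus the resource bounds below hold on every run, including those in which some call fails.

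{\bf Step a): Evolution time.}
We prove by induction on $k$ that $\mathrm{AIT}(h;k,\Delta,\epsilon)$ costs at most $CJ^7\sqrt k/\epsilon$, where $C=2^{55}$.

Put $i=L-m$. Using $j_0\le J-1$, $\log k\le J-8$ and $J\ge8$, we have
\begin{equation}
M_m\le32+4J+2\log J+2\log i\le9J+2\log i\le9Ji .
\label{reps}
\end{equation}
Moreover $2^{-m}\Delta\ge2^{i-1}\epsilon$, so
\begin{equation}
\sum_{m=0}^{L-1}\frac{M_m}{2^{-m}\Delta}\le\frac{9J}\epsilon\sum_{i\ge1}i2^{1-i}=\frac{36J}\epsilon .
\label{geometric}
\end{equation}

Consider one call $\mathrm{Est}(r;k,\delta)$. Since $W\le2^{22}J^6$, its Step 4 costs
$$
2Nt\le2^{27}W\sqrt k/\delta\le2^{49}J^6\sqrt k/\delta .
$$
If it makes recursive calls, then $2^{j_0}\ge2^{21}J^5$ and
$$
\frac{\sqrt{k_j}}{\delta_j}\le\frac{16\sqrt{Jk}}{2^{j_0/2}\delta}\le\frac{\sqrt k}{90J^2\delta}.
$$
There are at most $J$ such calls, and the parameter $J$ is nondecreasing in $k$. By induction they cost at most $CJ^6\sqrt k/(90\delta)$ together. By (\ref{geometric}), the total cost is at most
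$$
36\,(2^{49}+C/90)\,J^7\sqrt k/\epsilon\le CJ^7\sqrt k/\epsilon .
$$

{\bf Step b): Number of experiments.}
We prove by induction that one call of Algorithm 2 uses at most $2^{83}J^{12}k$ experiments. Its Step 4 uses $2N\le2^{82}J^{12}k$. Each recursive call has at most $J$ iterations, so by (\ref{reps}) it invokes Algorithm 2 at level $k_j$ at most $10J^2$ times. By (\ref{children}), the recursive calls use at most
$$
10J^2\cdot2^{83}J^{12}\cdot2^{-13}J^{-4}k\le2^{82}J^{12}k
$$
experiments. This closes the induction. The whole algorithm therefore uses
$$
N_{\rm exp}\le L(9J+2\log L)\,2^{83}J^{12}k
$$
experiments.

{\bf Step c): Implementation by forward evolution.}
Consider an ideal experiment with $r=x^*_G-w$. Let $Q$ be the product, up to phase, of a uniformly random subset of the list that defines $G$. Then $\E\,QPQ$ equals $P$ for $P\in G$ and vanishes for $P\in\mathcal P^*\setminus G$. Hence $\E\,QH(x^*)Q=H(x^*_G)$.

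Divide $t$ into $R$ steps of length $\theta=t/R$. In each step, draw a fresh $Q$ and apply $Qe^{-\ii\theta H(x^*)}Q$ to the first $n$ qubits. Then apply the known unitaries
$$
e^{\ii\theta w_PP}\otimes\one\quad(w_P\ne0),\qquad
e^{\ii\theta v_P(\ket P\bra I+\ket I\bra P)}\quad(v_P\ne0).
$$
These are Pauli rotations and two-level rotations in the Bell basis, and each takes $\mathrm{poly}(n)$ gates. The forward evolution time is exactly $t$.

Let $B\ge\|x^*\|_1+\|w\|_1+\|v\|_1$, and take $R\ge2Bt$. The channel of one step and the ideal channel for time $\theta$ agree to first order in $\theta$. Each differs from its first-order expansion by at most $e^{2B\theta}-1-2B\theta\le4B^2\theta^2$ in diamond norm. So the error of the whole experiment is at most $8B^2t^2/R$.

Every call has $\Delta\le1$. By clipping and Assumption 1, all iterates then have entries of magnitude at most $2$. The vector $w$ is a sum of restrictions of iterates, one from each enclosing call, and their sparsity levels at least halve along the chain. Thus $\|w\|_1\le4k$. Also $\|v\|_1\le\sum_j2^{j+1}k_j\le512J^2k$, and the same bound holds in deeper calls. We may therefore take $B=517J^2k$ throughout.

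Since $t\le T$, some $R=\mathrm{poly}(k,1/\epsilon)$ makes the error of every experiment at most $1/(128N_{\rm exp})$. Replacing the ideal experiments one at a time changes the success probability by at most $1/128$. By Theorem \ref{thm_conv}, it remains at least $1-2/128>0.98$.

Finally, all vectors are stored as lists of their nonzero entries. The operator $2O_P$ is the difference of the projectors onto the stabilizer states $(\ket I\mp\ii\ket P)/\sqrt2$. Hence its shadow estimates are computable in $\mathrm{poly}(n)$ time \cite{AG,HKP}, and the total computation is $\mathrm{poly}(n,k,1/\epsilon)$.
\end{proof}

\section*{Appendix E: Proof of Theorem \ref{thm_lp}}

For a learner and a Hamiltonian $H$, let $\Psi(H)$ be the direct sum of the unnormalized states at all the leaves. It is a unit vector. If $E_\lambda$ projects onto the summand of a leaf $\lambda$, then that leaf is reached with probability $\|E_\lambda\Psi(H)\|^2$. Both lower bounds use the following form of dimension counting.

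\begin{lemma}
\label{lem_count}
Let $\theta$ be uniform in a finite set $\Theta$ that indexes Hamiltonians $H_\theta$. Suppose that each leaf is declared correct for at most $b$ values of $\theta$. Then for every subspace $\mathcal U$, the probability $\rho$ of reaching a correct leaf satisfies
$$
\sqrt\rho\le\sqrt{b\dim\mathcal U/|\Theta|}+\sqrt{\E\,\mathrm{dist}(\Psi(H_\theta),\mathcal U)^2}.
$$
\end{lemma}

\begin{proof}
Let $\Pi_{\mathcal U}$ project onto $\mathcal U$, and let $E(\theta)$ be the sum of $E_\lambda$ over the leaves that are correct for $\theta$. Since $\sum_\theta E(\theta)\preceq b\one$,
$$
\sum_\theta\|E(\theta)\Pi_{\mathcal U}\Psi(H_\theta)\|^2\le\sum_\theta\mathrm{tr}(E(\theta)\Pi_{\mathcal U})\le b\dim\mathcal U .
$$
The claim follows from $\rho=\E\|E(\theta)\Psi(H_\theta)\|^2$ and Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_lp}]
Let $n_0$ be the largest integer with $d:=4^{n_0}-1\le k$. Then $n_0\le n$, $d\ge63$ and $d\ge k/5$. Put $D=2^{n_0}$. We consider vectors $\xi\in\{\pm1\}^d$ indexed by the nonidentity strings on the first $n_0$ qubits.

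{\bf Step a): A family of small norm.}
Every unit vector $\phi\in\mathbf C^D$ satisfies $\sum_P\bra\phi P\ket\phi^2\le D$. For uniform $\xi$, Hoeffding's inequality gives
$$
\Pr[|\bra\phi H(\xi)\ket\phi|>4D]\le2e^{-8D}.
$$
The unit sphere has a $1/4$-net with at most $9^{2D}$ points. The norm of a Hermitian matrix is at most twice the largest modulus of its quadratic form on this net. By a union bound, there is a set $\Xi$ of at least $2^{d-1}$ sign vectors with $\|H(\xi)\|_\op\le8D\le10\sqrt d$.

Put $\alpha=2\epsilon(10/d)^{1/p}\le1$, and take $x^*=\alpha\xi$ with $\xi$ uniform in $\Xi$. If $\|\hat x-x^*\|_p\le\epsilon$, then the signs of $\hat x$ differ from $\xi$ in at most $d/20$ places. So each leaf is correct for at most
$$
b=\sum_{q\le d/20}\binom dq\le2^{0.29d}
$$
vectors $\xi$, where we used the entropy bound for binomial sums.

{\bf Step b): Approximation by a polynomial.}
Suppose that $T\le\sqrt d/(1200\alpha)$. The formula defining $\Psi$ extends to an entire function
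$$
\Psi(\zeta\alpha H(\xi))=\sum_{q\ge0}\zeta^q\Psi_q(\xi),\qquad\zeta\in\mathbf C,
$$
in which $\Psi_q$ is a vector-valued polynomial of degree at most $q$ in $\xi$. For $\xi\in\Xi$, the evolution at a node $\nu$ multiplies norms by at most $\exp(10|\zeta|\alpha\sqrt d\,t_\nu)$. A measurement preserves the sum of the squared norms. Induction on the tree therefore gives
$$
\|\Psi(\zeta\alpha H(\xi))\|\le\exp(10|\zeta|\alpha\sqrt d\,T).
$$
Cauchy's estimate on the circle $|\zeta|=e$ yields $\|\Psi_q(\xi)\|\le e^{d/40-q}$. Hence $\Psi(\alpha H(\xi))$ is within $2e^{-d/40}$ of $\sum_{q\le d/20}\Psi_q(\xi)$.

On $\{\pm1\}^d$ this sum is a multilinear polynomial with at most $b$ vector coefficients. Let $\mathcal U$ be their span. Lemma \ref{lem_count} gives
$$
\sqrt{2/3}\le\sqrt{2^{1-0.42d}}+2e^{-d/40},
$$
which is false for $d\ge63$. Therefore
$$
T>\frac{\sqrt d}{1200\alpha}\ge\frac{(k/5)^{1/2+1/p}}{24000\,\epsilon}.
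$$
\end{proof}

\section*{Appendix F: Proof of Theorem \ref{thm_op}}

\begin{proof}
Put $d=\lfloor k/2\rfloor$ and $\alpha=32\epsilon/d$, so that $8\le d\le n/2$. For $c\in\mathbf F_2^n$, let $Z^c$ be the Pauli string with $Z^c\ket\omega=(-1)^{c\cdot\omega}\ket\omega$. Choose $a=(a_1,\dots,a_d)$ uniformly in $(\mathbf F_2^n)^d$, and put
$$
H_a=\alpha\sum_{i=1}^dZ^{a_i}.
$$
With probability at least $1-2^{-d}$ the $a_i$ are linearly independent, and then $H_a$ is an admissible input. We declare a leaf correct for $a$ if $a$ is independent and the output is within $\epsilon$ of $H_a$. A correct leaf is thus reached with probability $\rho\ge\frac23(1-2^{-d})>0.64$.

{\bf Step a): A leaf is correct for few inputs.}
Suppose that a leaf is correct for both $a$ and $a'$. Let $\Gamma$ be the set of entries of $a$ that do not occur in $a'$, and define $\Gamma'$ symmetrically. Then $|\Gamma|=|\Gamma'|$. Since $\Gamma$ is independent,
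$$
2^{-n}\prod_{c\in\Gamma}\Big(1+\tfrac12(-1)^{c\cdot\omega}\Big)
$$
is a probability distribution on $\omega\in\mathbf F_2^n$. Under it, the mean of $(-1)^{c\cdot\omega}$ is $2^{-q}$ if $c$ is a sum of $q$ distinct elements of $\Gamma$, and it is zero if $c$ lies outside their span. This mean equals $1/2$ on $\Gamma$ and is at most $1/4$ on $\Gamma'$. Averaging the diagonal of $H_a-H_{a'}$ gives
$$
\alpha|\Gamma'|/4\le\|H_a-H_{a'}\|_\op\le2\epsilon .
$$
So $|\Gamma'|\le d/4$. Given $a$, we can specify $a'$ by the positions of its new entries, their values, and the remaining entries. Hence a leaf is correct for at most
\begin{equation}
b=2^d\cdot2^{nd/4}\cdot d^d\le2^{nd/2}
\label{few}
\end{equation}
inputs, where we used $\log(2d)\le d/2\le n/4$.

{\bf Step b): The rank grows slowly.}
At any moment at any node, expand the unnormalized state in characters of $a$:
$$
\psi(a)=\sum_{y\in(\mathbf F_2^n)^d}(-1)^{\sum_ia_i\cdot y_i}\hat\psi(y),\qquad
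\hat\psi=\sum_y\hat\psi(y)\otimes\ket y .
$$
By Parseval's identity, $\|\hat\psi\|^2$ is the probability of reaching that node. Initially $\hat\psi$ is supported on $y=0$. The Kraus operators do not act on $y$. The operator $Z^{a_i}$ becomes the Hermitian unitary $X_i$ that adds the system string $\omega$ to $y_i$ and changes nothing else. Thus, at a node $\nu$, the vector $\hat\psi$ evolves under $\alpha A\otimes C_\nu$, where $A=\sum_iX_i$.

For $S\subset\{1,\dots,d\}$, let $F_S$ be multiplication by $\dim\mathrm{span}\{y_i:i\in S\}$. Our potential is $F=\E_SF_S$, where $S$ is a uniformly random subset. Put
$$
A_S=\sum_{i\in S}X_i-\sum_{i\notin S}X_i .
$$
For $i\notin S$ the operator $X_i$ commutes with $F_S$. Hence $[A,F_S]=[A_S,F_S]$.

Let $F'_S$ be multiplication by $\dim\mathrm{span}(\{y_i:i\in S\}\cup\{\omega\})$. It commutes with every $X_i$, and $F'_S-F_S$ takes only the values $0$ and $1$. So $D_S=F_S-F'_S+\frac12\one$ has norm $1/2$ and satisfies $[A,F_S]=[A_S,D_S]$. It follows that
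$$
\big|\bra{\hat\psi}[A\otimes C_\nu,F_S]\ket{\hat\psi}\big|
\le2\|A_S\hat\psi\|\,\|D_S\hat\psi\|\le\|A_S\hat\psi\|\,\|\hat\psi\| .
$$
The signs in $A_S$ are independent and uniform, and $\hat\psi$ does not depend on $S$. Hence $\E_S\|A_S\hat\psi\|^2=d\|\hat\psi\|^2$, and
$$
\Big|\frac{\mathrm d}{\mathrm dt}\bra{\hat\psi}F\ket{\hat\psi}\Big|\le\alpha\sqrt d\,\|\hat\psi\|^2 .
$$
Since $F$ acts only on $y$, a measurement preserves the sum of $\bra{\hat\psi}F\ket{\hat\psi}$ over the children. Summing over the tree, the Fourier transform $\hat\Psi$ of $\Psi(H_a)$ satisfies
$$
\bra{\hat\Psi}F\ket{\hat\Psi}\le\alpha\sqrt d\sum_\nu t_\nu\Pr[\nu\text{ is reached}]\le\alpha\sqrt d\,T .
$$
For every $S$ we have $\mathrm{rank}(y)\le F_S(y)+F_{S^c}(y)$, so $\mathrm{rank}(y)\le2F(y)$. By Markov's inequality,
\begin{equation}
\sum_{\mathrm{rank}(y)>d/8}\|\hat\Psi(y)\|^2\le\frac{16\alpha T}{\sqrt d}.
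\label{ranktail}
\end{equation}

{\bf Step c): Counting dimensions.}
Let $\mathcal U$ be spanned by the vectors $\hat\Psi(y)$ with $\mathrm{rank}(y)\le d/8$. An $n\times d$ binary matrix of rank at most $q$ is a product of an $n\times q$ matrix and a $q\times d$ matrix. Hence
$$
\dim\mathcal U\le2^{(n+d)d/8}\le2^{3nd/16}.
$$
By Parseval's identity, $\E\,\mathrm{dist}(\Psi(H_a),\mathcal U)^2$ is at most the left side of (\ref{ranktail}). Lemma \ref{lem_count} and (\ref{few}) now give
$$
0.8\le2^{-5nd/32}+\big(16\alpha T/\sqrt d\big)^{1/2}.
$$
Since $nd\ge128$, this forces $16\alpha T/\sqrt d\ge1/2$. Therefore $T\ge\sqrt d/(32\alpha)=d^{3/2}/(1024\epsilon)$.
\end{proof}

\end{document}
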